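\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Fundamental Groups and the Noncollapsed Milnor Conjecture]{Fundamental Groups of Manifolds with Nonnegative Ricci Curvature and the Noncollapsed Milnor Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fundamental groups of complete manifolds with $\Ric\ge0$. They are exactly the countable virtually nilpotent groups of finite rank, so that for instance $\Q$ and the rational Heisenberg group occur. We also build a complete manifold with $\Ric>0$ and $\pi_1=\Q/\Z$ whose universal cover has Euclidean volume growth. This disproves the noncollapsed form of the Milnor conjecture.

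Both results use a way of removing a submanifold of codimension three while keeping the Ricci curvature positive. For the first, it lets us impose arbitrary relations on a nilpotent lattice. For the second, it produces a loop of torus invariant metrics with $\Ric>0$ whose monodromy shears the torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M^n$ be complete with $\Ric\ge0$. Milnor \cite{Milnor} showed that finitely generated subgroups of $\pi_1(M)$ have polynomial growth, and they are therefore virtually nilpotent by Gromov \cite{Gromov}. Conversely, Wei \cite{Wei} and Wilking \cite{Wilking} realized every finitely generated virtually nilpotent group as such a fundamental group. Milnor conjectured that $\pi_1(M)$ is always finitely generated, which would have made this a classification.

Without finite generation, the known restriction is due to Kapovitch and Wilking. A group has \emph{rank} at most $k$ if each of its finitely generated subgroups can be generated by $k$ elements. By \cite[Corollary 4]{KW}, if $M^n$ is open then
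\begin{equation}\label{e:KW}
\begin{gathered}
\pi_1(M)\text{ has a nilpotent subgroup of index at most }C(n)\\
\text{whose rank and nilpotency class are at most }n.
\end{gathered}
\end{equation}
For closed $M$ one may apply this to $M\times\R$.

Bru\`e, Naber and Semola disproved Milnor's conjecture by realizing every subgroup of $\Q/\Z$, first in dimension seven \cite{BNS7} and then in dimension six \cite{BNS6}. Wu and Yan \cite{WY} realized these groups in dimension five, and the Pr\"ufer $2$-group in dimension four. All these groups are abelian torsion groups. It is asked in \cite{BNS6} whether the rational points of a nilpotent Lie group can occur, and in \cite{BNSnil} whether $\pi_1(M)$ always has a normal abelian subgroup with finitely generated quotient.

A second problem left open, \cite[Question 1.2]{BNS7}, is whether $\pi_1(M)$ is finitely generated when the universal cover has Euclidean volume growth. Pan and Rong \cite{PR} conjectured that it is. Pan \cite{Pan} proved this under a stability assumption on the tangent cones at infinity, and Huang and Huang \cite{HH} proved it in dimension four. See \cite{Huang} for dimension five.

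\subsection{Main Results on Fundamental Groups}

Our first result says that \eqref{e:KW} is the only restriction.

\begin{theorem}[Classification of Fundamental Groups]\label{t:A}
For a group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is the fundamental group of a complete manifold with $\Ric\ge0$.
\item $\Gamma$ is the fundamental group of a complete manifold with $\Ric>0$.
\item $\Gamma$ is countable and has a nilpotent subgroup of finite index and finite rank.
\end{enumerate}
If the subgroup in (3) has index, rank and class at most $k$, then the dimension in (2) can be taken to depend only on $k$.
\end{theorem}

Thus $\Q$ occurs, as do the rational points of every unipotent matrix group and the sum $\bigoplus_pH_3(\Z/p)$ of finite Heisenberg groups. This answers both of the questions on groups quoted above. Our second result settles the noncollapsed problem.

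\begin{theorem}[Noncollapsed Counterexample]\label{t:B}
For every $\Gamma\le\Q/\Z$ there is a complete manifold $M^n$, $n=117$, with $\Ric>0$ and $\pi_1(M)=\Gamma$, whose universal cover satisfies $\Vol(B_r(\tilde p))\ge vr^n$ for some $v>0$ and all $r>0$.
\end{theorem}

The construction in \cite{BNS7} untwists a circle action of slope $q$ along a path of metrics which depends on $q$, and it loses volume as $q\to\infty$. We instead go $q$ times around one fixed loop.

\begin{lemma}[A Shearing Loop]\label{l:loop}
There are a closed simply connected manifold $P^{12}$ with a free $T^2$-action, a path $g_t$, $t\in[0,1]$, of invariant metrics with $\Ric>0$, and a diffeomorphism $\phi$ of $P$ such that
\[
g_1=\phi^*g_0,\qquad \phi((\alpha,\beta)\cdot w)=(\alpha,\beta-\alpha)\cdot\phi(w).
\]
Moreover, there is a smooth map $U$ from $P$ to the unit quaternions with $U((\alpha,\beta)\cdot w)=e^{i\beta}U(w)$.
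\end{lemma}

Several ingredients come from earlier work. Both proofs follow the scheme of \cite{BNS7}, in which one alternately glues copies of a space into a symmetric model and untwists the action. The collapsing metrics on nilmanifolds are those of \cite{Wei}, and the wreath product reduction is from \cite{Wilking}. Lemma \ref{l:conf} is a form of the time change for Bakry--\'Emery curvature, see \cite{HS,CMT}. Our surgery is related to those of \cite{SY,HNW,RT}, and changing a circle bundle across a set of codimension three appears in \cite{BNSnil}. The torus bundle metrics follow \cite{GPT}. Necks of constant volume, and cross sections degenerating to suspensions, come from \cite{CN}.

Our dimensions are large and have not been optimized. For subgroups of $\Q/\Z$, Theorem \ref{t:A} does not improve on the dimensions in \cite{BNS7,BNS6,WY}. We do not settle the following.

\begin{question}
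What is the least dimension in which Theorem \ref{t:B} holds? Which groups occur in dimension four, and in particular does $\Q/\Z$, as asked in \cite{WY}?
\end{question}

\section{Geometric and Topological Outline}

\subsection{Outline for Theorem \ref{t:A}}
We write a nilpotent group of finite rank as a limit of quotients $F_j/K_j$, where the $F_j$ are increasing lattices in one nilpotent Lie group $N$. The $j$th stage has fundamental group $F_j/K_j$, and at infinity it looks like $\R^m\times(F_j\backslash N)$ times some spheres. To enlarge a lattice $F$ by a prime index $p$, we glue the previous stage into $\R^m\times(F\backslash N)$ at the $p$ points of an orbit and divide by $\Z/p$. To impose relations we glue in a second space at the same time. It is an iterated circle bundle over a base from which sets of codimension three have been removed, and the removals kill the unwanted circles.

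Throughout we allow some negative Ricci curvature, provided it is dominated by the Laplacian of an auxiliary superharmonic function. A single conformal change and warped product at the end remove it.

\subsection{Outline for Theorem \ref{t:B}}
Here the cross sections are $P\times S^{104}$, and each stage may lose only a summable fraction of the volume. The untwisting uses metrics which are all isometric to members of one compact family, so it costs no volume. The gluing takes place in a smoothing of a space close to $\R^4\times C(S^{100}\times P)$, at $p$ points of the edge $\R^4$. The volume density there is almost the density at infinity, so this costs as little as we like.

\section{Inductive Construction for Theorem \ref{t:A}}\label{s:A}

\subsection{Decomposing the Group}
Let $\Gamma$ be countable and nilpotent, with rank and class at most $k$. Let $N$ be the real Malcev completion of the free nilpotent group $\mathbf F$ of rank $k$ and class $k$, and put $d=\dim N$.

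\begin{lemma}\label{l:group}
There are lattices $F_0\le F_1\le\cdots$ in $N$, a connected normal subgroup $N'\le N$, and an increasing sequence of lattices $K_j$ in $N'$, such that $K_j\triangleleft F_j$ and $\Gamma=\varinjlim F_j/K_j$.
\end{lemma}

\begin{proof}
Exhaust $\Gamma$ by finitely generated subgroups $\Gamma_j$ and choose surjections $\pi_j:\mathbf F\to\Gamma_j$. The Hirsch lengths are at most $d$, so we may assume they are all equal. Then $\Gamma_j$ has finite index in $\Gamma_{j+1}$, and $H_1(\Gamma_j;\Q)\to H_1(\Gamma_{j+1};\Q)$ is onto.

Lift the inclusion to an endomorphism of $\mathbf F$, and let $L$ be the induced map on $H_1(\mathbf F;\Q)=\Q^k$. The kernel $W$ of $\Q^k\to H_1(\Gamma_{j+1};\Q)$ is spanned by the image of $\ker\pi_{j+1}$, and $L$ induces an isomorphism $\Q^k/L^{-1}W\to\Q^k/W$. Choose a homomorphism $L'$ from $\Z^k$ to the image of $\ker\pi_{j+1}$ which rationally maps $L^{-1}W$ isomorphically onto $W$. For a large integer $t$, the map $L+tL'$ is invertible. It is induced by another lift, obtained by multiplying the images of the free generators by elements of $\ker\pi_{j+1}$. This lift extends to an automorphism of $N$.

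These automorphisms identify the successive copies of $\mathbf F$ with increasing lattices $F_j$. The groups $K_j=\ker\pi_j$ increase and have constant Hirsch length, so they have a common Malcev closure $N'$.
\end{proof}

From now on lattices in $N$ are commensurable with $F_0$. Choose a rational central series $N=N_0>\dots>N_d=1$ with one dimensional quotients and with $N'=N_{d'}$ for some $d'$. Let $\theta_1,\dots,\theta_d$ be an adapted left invariant coframe, so that $d\theta_i$ involves only $\theta_1,\dots,\theta_{i-1}$. For a lattice $F$ put $X_i=F\backslash N/N_i$. Then $X_i\to X_{i-1}$ is a principal circle bundle, and a constant multiple of $\theta_i$ is a connection form.

\subsection{Models}
Set
\[
a_i=2^{i+1}-2,\qquad a=\sum_{i=1}^d(a_i+a_i^2),\qquad A=3a_d+4 .
\]
For an even integer $m$ set
\[
b=4A(A+1)m,\qquad n=m+b+3d,\qquad \Lambda=2n,\qquad \epsilon=\frac m{4\Lambda}\le\frac18 .
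\]
Since $n/m$ is bounded, we can fix $m=m(d)$ such that
\begin{equation}\label{e:m}
m\ge 8a+16,\qquad m\ge2d^d+2d^2+2,\qquad \epsilon m/4\ge5a+2 .
\end{equation}
For a function $u$ on a Riemannian manifold write
\[
Q(u)=-\Delta u-\Lambda|\nabla u|^2 .
\]

A \emph{conical $F$-end} is the quotient by $F$ of $[r_0,\infty)\times S^{m-1}\times S^b\times(S^2)^d\times N$, equipped with
\begin{equation}\label{e:end}
\begin{aligned}
g&=dr^2+\lambda^2r^2g_{S^{m-1}}+c_0^2g_{S^b}+\sum_{i=1}^d c_i^2g_{S^2}+\sum_{i=1}^d\hat c_i^{\,2}r^{-2a_i}\theta_i^2,\\
u&=c-\epsilon\log r .
\end{aligned}
\end{equation}
Here $0<\lambda\le1$, and $c_i,\hat c_i>0$ and $c$ are constants. The end is \emph{standard} if $\lambda=c_i=\hat c_i=1$ and $c=0$. It is \emph{twisted by} $\varrho:F\to U(m/2)$ if $F$ also acts on $S^{m-1}$ through $\varrho$.

An \emph{$(F,K)$-model} is a connected Riemannian manifold $(E^n,g)$ with a function $u$ such that:
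\begin{enumerate}
\item[(I1)] $Q(u)>0$ and $\Ric+Q(u)g>0$.
\item[(I2)] $-\Delta u<e^{4u}$.
\item[(I3)] Outside a compact set, $(E,g,u)$ is a standard $F$-end.
\item[(I4)] The map $F\to\pi_1(E)$ induced by the end is onto, with kernel $K$.
\end{enumerate}

\subsection{The Steps of the Inductive Construction}
The next three Propositions are proved in Section \ref{s:steps}.

\begin{proposition}[Step 1: The Base Model]\label{p:1}
For every lattice $F$ there is an $(F,F\cap N')$-model.
\end{proposition}

\begin{proposition}[Step 2: Untwisting]\label{p:2}
Suppose the flat Hermitian bundle over $F\backslash N$ defined by $\varrho$ is topologically trivial. Then, beyond any sufficiently large radius, a conical $F$-end twisted by $\varrho$ can be modified so that it is eventually standard and satisfies (I1) and (I2).
\end{proposition}

\begin{proposition}[Step 3: Extending the Lattice]\label{p:3}
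Let $F\triangleleft F'$ be lattices with $[F':F]$ prime or equal to $1$. Let $E^1,\dots,E^q$ be $(F,K^i)$-models. Then there is an $(F',K')$-model $E'$, where $K'$ is the normal closure of $\bigcup K^i$ in $F'$. Any given compact part of $E^i$ embeds isometrically in $E'$, preserving $u$ and inducing the natural map $F/K^i\to F'/K'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:A}]
Clearly (2) implies (1), and (1) implies (3) by \eqref{e:KW}. For the remaining implication suppose first that $\Gamma$ is nilpotent, and use Lemma \ref{l:group}. Two nested lattices in $N$ are joined by a finite chain of normal inclusions of prime index. We may therefore apply Proposition \ref{p:3} along such a chain.

There is an $(F_j,K_j)$-model for each $j$. Indeed, let $F^\circ\le F_j$ be the preimage of a torsion free subgroup of finite index in $F_j/K_j$. As $(F_j\cap N')/K_j$ is finite, we have $F^\circ\cap N'=K_j$. Apply Proposition \ref{p:1} to $F^\circ$, and extend the lattice to $F_j$.

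Now let $E_j$ be an $(F_j,K_j)$-model. Extend its lattice to $F_{j+1}$, which gives a model whose kernel lies in $K_{j+1}$. Then apply Proposition \ref{p:3} with $F=F'=F_{j+1}$ to this model and to an $(F_{j+1},K_{j+1})$-model. We get an $(F_{j+1},K_{j+1})$-model $E_{j+1}$ which contains $C_j=E_j\setminus\{r>R_j\}$, with $R_j$ as large as we like.

Choose the $R_j$ so that $C_{j-1}\subset C_j$, and so that $C_j\setminus C_{j-1}$ contains an annulus of the standard end of width at least $1$ for $e^{2u}g$. On $E=\bigcup C_j$ the metric $e^{2u}g$ is then complete, (I1) and (I2) hold, and $\pi_1(E)=\varinjlim F_j/K_j=\Gamma$. By Lemma \ref{l:conf} below, $E\times S^{n-2}$ has a complete metric with $\Ric>0$. Its dimension depends only on $k$.

In general, passing to the normal core gives a normal nilpotent subgroup $\Gamma_0$ with $\Phi=\Gamma/\Gamma_0$ of order at most $k!$. Let $\tilde M$ be the universal cover of the manifold just built for $\Gamma_0$. The group $\Gamma$ embeds in the wreath product $\Gamma_0^\Phi\rtimes\Phi$, and $\Phi$ embeds in $SU(|\Phi|+1)$. The wreath product acts freely, properly and isometrically on $\tilde M^\Phi\times SU(|\Phi|+1)$. Divide by $\Gamma$, and multiply by a sphere to reach a dimension depending only on $k$.
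\end{proof}

\section{Inductive Construction for Theorem \ref{t:B}}\label{s:B}

Here and in Section \ref{s:noncollapsed} we reset the notation to $m=100$, $d=12$ and $n=m+d+5$. Let $P$ and $g_0$ be as in Lemma \ref{l:loop}, and put
\[
Y=P\times S^{m+4},\qquad S^{m+4}\subset\R^4\times\R^{m+1}.
\]
We identify $\R^4$ with the quaternions and let $T^2$ act freely on $Y$ by
\begin{equation}\label{e:action}
(\alpha,\beta)\cdot(w,x,z)=((\alpha,\beta)\cdot w,\,e^{i\beta}x,\,z).
\end{equation}
The \emph{$(1,q)$-action} is the restriction to the circle $\{(\theta,q\theta)\}$.

For a metric $g$ on $Y$, let $g^{V}$ be its constant multiple of volume $V$. A path $g_t$ is \emph{$V$-admissible} if $g_t^V$ has $\Ric>n-2$ for all $t$. It is then $V'$-admissible for all $V'\le V$. A compact path of metrics with $\Ric>0$ is $V$-admissible once $V$ is small.

A boundary component has \emph{type $g$} if, after rescaling the manifold, it is isometric to $(Y,g)$ and its principal curvatures for the outward normal exceed $1$. When a finite group acts, the isometry is required to be equivariant.

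\subsection{The Steps of the Inductive Construction}
There are a product metric $g_Y=g_0+\delta^2g_{S^{m+4}}$ and a constant $V_*>0$ for which the following hold. They are proved in Sections \ref{s:mcg} and \ref{s:noncollapsed}.

\begin{proposition}[Step 1: Necks]\label{p:neck}
Let $\Omega^n$ be compact with $\Ric>0$, with a free isometric action of a finite group and with boundary of type $h_0^V$. Let $h_t$ be a $V$-admissible path of invariant metrics. Then one can equivariantly attach an arbitrarily long collar to get $\Omega'$ with $\Ric>0$, with boundary of type $h_1^V$, and with $\Vol(\Omega')\ge c(n)V\diam(\Omega')^n$.
\end{proposition}

\begin{proposition}[Step 2: Uniform Untwisting]\label{p:twist}
For every integer $q\ge0$ there is a $V_*$-admissible path of metrics, invariant under the $(1,q)$-action, from $g_Y$ to $\phi_q^*g_Y$. Here $\phi_q$ is a diffeomorphism which conjugates the $(1,q)$-action to the $(1,0)$-action.
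\end{proposition}

\begin{proposition}[Step 3: The Gluing Block]\label{p:block}
Let $V\le V_*$, $p\ge2$ and $0<\eta<1$. There are $V'\in((1-\eta)V,V)$, a metric $\hat g$ on $Y$, and a metric with $\Ric>0$ on $\mathcal A=P\times W$, such that:
\begin{enumerate}
\item $W$ is a ball in $\R^4\times\R^{m+1}$ with $p$ balls removed. The group $S^1\times\Z/p\le T^2$ acts isometrically on $\mathcal A$ by \eqref{e:action}, and $\Z/p$ permutes the holes cyclically.
\item $\hat g$ is joined to $g_Y$ by a $V$-admissible path of $T^2$-invariant metrics.
\item The outer boundary has type $\hat g^{V'}$, equivariantly for $S^1\times\Z/p$.
\item After rescaling $\mathcal A$, each inner boundary is $S^1$-equivariantly isometric to $\hat g^V$, with principal curvatures at least $-1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:B}]
Let $\Gamma_j\le S^1$ be the subgroup of order $(j+1)!$. We build compact simply connected manifolds $\Omega_j$ with $\Ric>0$ and free isometric $\Gamma_j$-actions. The boundary will have type $g_Y^{V_j}$ with $V_j\le V_*$, and $\Gamma_j$ will act on it through the $(1,0)$-action.

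For $\Omega_0$, take a ball of radius $1$ in $S^{m+5}$ and the warped product with $P$ whose warping function is a small multiple of $14-\cos r$. By \eqref{e:warp} it has $\Ric>0$. Its boundary is strictly convex and carries a product metric. For small $V_0$, a neck changes the type to $g_Y^{V_0}$.

Given $\Omega_j$, put $q=|\Gamma_j|$ and $p=j+2$. Apply Proposition \ref{p:block} with $V=V_j$ and $\eta=2^{-j-1}$, and put $V_{j+1}=V'$. Let $\Gamma_{j+1}$ act on $\mathcal A$ through $\theta\mapsto(\theta,q\theta)$. The stabilizer of a hole is $\Gamma_j$, and it acts through the $(1,0)$-action.

Attach a neck to $\Omega_j$ to change its type to $\hat g^{V_j}$, and call the result $\Omega_j'$. By (4) and Lemma \ref{l:glue}, we can fill the holes of a rescaled $\mathcal A$ with the $p$ components of $\Gamma_{j+1}\times_{\Gamma_j}\Omega_j'$. The resulting manifold is simply connected, has a free $\Gamma_{j+1}$-action, and has type $\hat g^{V_{j+1}}$. Finally attach a neck along the path in (2), followed by the path of Proposition \ref{p:twist}. This gives $\Omega_{j+1}$.

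Let $\tilde M=\bigcup\Omega_j$, where we keep one distinguished copy of $\Omega_j$ in $\Omega_{j+1}$. The metric on $\Omega_j$ is changed only once more, near its boundary, and we may keep it within a factor $2$. With long necks, $\tilde M$ is complete and simply connected with $\Ric>0$. The group $\bigcup\Gamma_j=\Q/\Z$ acts freely and isometrically. The action is proper, since elements outside $\Gamma_j$ move $\Omega_j$ off itself.

We have $V_\infty=\lim V_j>0$. For $\tilde p\in\Omega_0$ and $D_j=\diam\,\Omega_j\to\infty$, Proposition \ref{p:neck} gives $\Vol(B_{2D_j}(\tilde p))\ge c(n)V_\infty D_j^n$. Bishop--Gromov monotonicity then gives Euclidean volume growth. Put $M=\tilde M/\Gamma$.
\end{proof}

\section{Preliminaries}

\subsection{Warped Products}
Consider $g_B+\sum e^{2w_i}g_i$, where the $w_i$ are functions on $B$ and the $i$th fiber has dimension $d_i$. The mixed Ricci terms vanish, and for a unit vector $\xi$ in the $i$th fiber
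\begin{equation}\label{e:warp}
\begin{aligned}
\Ric|_{TB}&=\Ric_B-\sum d_i(\nabla^2w_i+dw_i\otimes dw_i),\\
\Ric(\xi,\xi)&=\Ric_{\rm fiber}(\xi,\xi)-\Delta w_i .
\end{aligned}
\end{equation}
Here $\Delta=\Delta_B+\sum d_i\la\nabla w_i,\nabla\,\cdot\,\ra$ is the Laplacian of the total space.

The same formulas hold when the fibers include $N$ with the metric $\sum e^{2w_i}\theta_i^2$. In that case the vertical block is the Ricci tensor of this left invariant metric minus $\mathrm{diag}(\Delta w_i)$, as in \cite{Wei}. The mixed terms vanish because they are traces of a diagonal matrix times a strictly triangular one.

\subsection{Connections}
Suppose a fiber with warping function $e^w$ is twisted by a connection with curvature $\mathcal F$, for a compact group of isometries. Let $\ell$ bound the lengths of the action fields. By the submersion formulas \cite[Chapter 9]{Besse}, the Ricci tensor differs from that of the warped product by
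\begin{equation}\label{e:conn}
O\big(\ell^2|\mathcal F|^2+\ell|\nabla\mathcal F|+\ell|\mathcal F||\nabla w|\big).
\end{equation}
Laplacians of functions on the base, and of invariant functions on the fiber, are unchanged.

\subsection{Conformal Changes}
For a metric $g$ in dimension $n$ we have
\begin{equation}\label{e:conf}
\Ric_{e^{2u}g}=\Ric_g-(n-2)(\nabla^2u-du\otimes du)-(\Delta u+(n-2)|\nabla u|^2)g .
\end{equation}

\begin{lemma}\label{l:conf}
Let $n\ge4$ and $\Lambda\ge2n$. Suppose $(E^n,g)$ satisfies $\Ric+Q(u)g>0$ and $-\Delta u<\delta^{-2}e^{4u}$. Then $e^{2u}g+\delta^2e^{-2u}g_{S^{n-2}}$ has $\Ric>0$.
\end{lemma}

\begin{proof}
In the metric $e^{2u}g$, the Hessian of $e^{-u}$ is $e^{-u}(-\nabla^2u+3du\otimes du-|\nabla u|^2g)$. By \eqref{e:warp} and \eqref{e:conf}, the horizontal Ricci tensor is
\[
\Ric_g-(\Delta u)g-2(n-2)du\otimes du .
\]
On unit vertical vectors the Ricci curvature is $(n-3)\delta^{-2}e^{2u}+e^{-2u}\Delta u$.
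\end{proof}

\subsection{Gluing}
We use Perelman's gluing lemma \cite[Section 4]{Perelman}; see \cite{BWW} and \cite[Section 3]{WY} for details.

\begin{lemma}\label{l:glue}
Let two compact manifolds with $\Ric>0$ be glued along isometric boundary components, and suppose the sum of the second fundamental forms is positive definite. Then the metric can be smoothed with $\Ric>0$, by an arbitrarily $C^0$-small change in an arbitrarily thin collar.
\end{lemma}

For a free action of a finite group we apply this in the quotient.

\section{Drilling in Codimension Three}

Let $\Sigma\subset E$ be a closed submanifold of codimension three, with open tubular neighborhood $\nu$. Define
\[
E^\Sigma=\big((E\setminus\nu)\times S^2\big)\cup\big(\partial\nu\times D^3\big).
\]
The projection $E^\Sigma\to E\setminus\nu$ has a section. By van Kampen's theorem and general position, it induces an isomorphism $\pi_1(E^\Sigma)\cong\pi_1(E)$.

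\begin{lemma}[Drilling]\label{l:drill}
Fix any $\Lambda\ge1$. Suppose $\Ric+Q(u)g>0$ on $E$, and that either $E$ is compact or $Q(u)>0$. Then for all small $\delta$ there is a pair $(g',u')$ on $E^\Sigma$ with $\Ric+Q(u')g'>0$ which equals $(g+\delta^2g_{S^2},u)$ outside a given neighborhood of $\Sigma$. If $Q(u)>0$ then $Q(u')>0$. The construction is smooth in compact families of submanifolds.
\end{lemma}

\subsection{The Bubble}
On $Z=S^2\times\R^3$ consider $dt^2+h^2g_{S^2}+f^2g_{S^2}$. Let $f$ be concave, equal to $\sin t$ on $[0,1]$ and constant for $t\ge2$. Let $h=1$ on $[0,\frac12]$ and $h'=\lambda_0$ for $t\ge1$, with $0\le h''\le C\lambda_0$. For small $\lambda_0$, \eqref{e:warp} gives $\Ric\ge0$. For $t\ge2$ we have $h=\lambda_0r$, where $r-t$ is constant.

For $t\ge3$, replace $\lambda_0$ by a nondecreasing function $\lambda(r)$ which equals $1$ for $r\ge r_1$. Taking $r_1$ large, we can make the first two derivatives of $\log\lambda$ in $\log r$ smaller than any given $\eta$. Then $\Ric\ge-C\eta r^{-2}$ where $\lambda$ varies, and $\Ric\ge0$ elsewhere.

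For $t\ge3$ put $w=1+(r_1/r)^{1/2}$. Since $rh'/h\ge1$,
\[
-\Delta w=\big(rh'/h-\tfrac34\big)r_1^{1/2}r^{-5/2}\ge\tfrac14r_1^{1/2}r^{-5/2}.
\]
In particular $-\Delta w/w\ge1/(8r^2)$ for $r\le r_1$. Extend $w$ to $t\le3$ with $\Delta w<0$, by choosing the flux $-h^2f^2w'$ to increase strictly from $0$. Put $v=\Lambda^{-1}\log w$, so that $Q(v)=-\Delta w/(\Lambda w)$. For small $\eta$, both $Q(v)$ and $\Ric+Q(v)g$ are positive on $Z$.

Rescale to a space $Z_\delta$ in which the second sphere eventually has radius $\delta$. For $r\ge C\delta$ it is flat $\R^3$ times $S^2_\delta$, and there $v=\Lambda^{-1}\log(1+c_1(\delta/r)^{1/2})$. On all of $Z_\delta$,
\begin{equation}\label{e:bubble}
Q(v)\ge c\,\delta^{1/2}(\delta+t)^{-5/2},\qquad \Ric+Q(v)g\ge c\,\delta^{1/2}(\delta+t)^{-5/2}g .
\end{equation}

\subsection{Proof of Lemma \ref{l:drill}}
Let $r$ be the distance to $\Sigma$, let $\pi$ be the nearest point projection, and put $R=\delta^{1/2}$. Let $g_\nu$ be the metric on the normal bundle with Euclidean fibers, determined by $g|_\Sigma$ and the normal connection. Under the normal exponential map, $g$ and $g_\nu$ agree along $\Sigma$, and $r$ is the distance function for both.

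Using a cutoff $\chi(r/R)$, interpolate between $(g_\nu,u\circ\pi)$ on $r\le R$ and $(g,u)$ on $r\ge2R$. Call the result $(\bar g,\bar u)$. On $r\le2R$ we have $|\Ric|+|\Delta\bar u|=O(1/R)$ and $|\nabla\bar u|=O(1)$. Near $\Sigma$ we have $\Delta r=2/r+O(1)$, uniformly in $\delta$.

The set $\{r\le R\}\times S^2_\delta$ is a bundle over $\Sigma$ with structure group $O(3)$. Replace its fiber by the corresponding part of $Z_\delta$, keeping the connection. This defines $g'$. Put $u'=\bar u+v$, with $v$ cut off on $r_0/2\le r\le r_0$, where $r_0$ is small and independent of $\delta$. We have
\[
Q(\bar u+v)=Q(\bar u)+Q(v)-2\Lambda\la\nabla\bar u,\nabla v\ra .
\]
For $R\le r\le r_0/2$ we have $Q(v)\ge c\delta^{1/2}r^{-5/2}$ and $|\nabla v|\le C\delta^{1/2}r^{-3/2}$. If $r_0$ is small, the last two terms above therefore sum to at least $\frac c2\delta^{1/2}r^{-5/2}$. There are four regions to check.
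\begin{enumerate}
\item On $r_0/2\le r\le r_0$, we have $u'\to u$ in $C^2$ as $\delta\to0$.
\item On $2R\le r\le r_0/2$, the metric is unchanged and $Q(u')\ge Q(u)$.
\item On $R\le r\le2R$, the gain is at least $c\delta^{-3/4}$ and the errors are $O(\delta^{-1/2})$.
\item On the inner bundle, $\nabla\bar u\perp\nabla v$ and $Q(\bar u)=O(1)$. By \eqref{e:conn}, the Ricci tensor is that of the fiber up to $O(1)$. The bounds \eqref{e:bubble} are at least $c\delta^{-3/4}$ there.
\end{enumerate}
Outside the bubble, the new $S^2$ directions have Ricci curvature $\delta^{-2}$. Thus the required inequalities hold for small $\delta$. Once $r_0$, $\delta$ and the cutoffs are fixed, no choices are involved, which gives the statement on families. \qed

\section{The Three Steps for Theorem \ref{t:A}}\label{s:steps}

We use the notation of Section \ref{s:A}.

\subsection{Slowly Varying Ends}
Consider metrics $dr^2+\sum h_\nu(r)^2g_\nu$ with the same factors as in \eqref{e:end}, possibly with some of the $S^2$ factors and some of the last $\theta_i$ omitted. Let $u=u(r)$. A dot denotes the derivative in $\log r$. Define the \emph{slopes} $\beta_\nu=\dot h_\nu/h_\nu$ and put $\Theta=\sum d_\nu\beta_\nu$. By \eqref{e:warp},
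\begin{equation}\label{e:slopes}
\begin{aligned}
r^2\Ric(\partial_r,\partial_r)&=\sum d_\nu(\beta_\nu-\beta_\nu^2-\dot\beta_\nu),\\
r^2\Ric|_\nu&=r^2\Ric_{\rm fiber}-\dot\beta_\nu-\beta_\nu(\Theta-1),\\
r^2Q(u)&=-\ddot u-\dot u(\Theta-1)-\Lambda\dot u^2 .
\end{aligned}
\end{equation}
Call a vector of slopes \emph{basic} if each $S^2$ has slope $0$, each $\theta_i$ has slope in $[-a_i,0]$, and the slopes $(\beta,\gamma)$ of $S^{m-1}$ and $S^b$ lie in
\[
\big(\{1\}\times[0,\tfrac12]\big)\cup\big([-A,1]\times\{\tfrac12\}\big).
\]

\begin{lemma}\label{l:slopes}
There is $\eta>0$ such that $r^2Q(u)\ge1$ and $r^2(\Ric+Q(u)g)\ge g$ wherever the following hold:
\begin{enumerate}
\item The slopes are $\eta$-close to a basic vector, and $|\dot\beta_\nu|,|\dot u+\epsilon|,|\ddot u|\le\eta$.
\item Every sphere has radius at most $r/\sqrt n$. If the basic vector has $(\beta,\gamma)=(1,0)$, it is enough that $S^{m-1}$ have radius at most $r$.
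\item The nilpotent factor has $\Ric\ge-\eta r^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first $\eta=0$. The choice of $b$ and \eqref{e:m} give $3m/4\le\Theta-1\le n$. Hence
\[
r^2Q(u)\ge\tfrac34\epsilon m-\Lambda\epsilon^2=\tfrac12\epsilon m\ge10a+4 .
\]
The first line of \eqref{e:slopes} is at least $-a$, because $b/4\ge(m-1)A(A+1)$. The second line is nonnegative for every factor. In the exceptional case of (2), this follows from $\Theta-1\le m-2$. The claim follows by continuity.
\end{proof}

Suppose the coefficient of $\theta_i$ is comparable to $r^{-a_i}$ for each $i$. Since $a_i=2a_{i-1}+2$, the structure constants in an orthonormal frame are $O(r^{-2})$. The nilpotent factor then has $\Ric=O(r^{-4})$, so (3) holds for large $r$. Also, if the slopes are bounded and $u+\epsilon\log r$ is bounded along with its first two derivatives in $\log r$, then $\Delta u=O(r^{-2})$ and $e^{4u}\ge cr^{-1/2}$. So (I2) holds for large $r$.

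In particular, we can \emph{adjust constants}. A conical end can be changed into any other with the same twisting, preserving (I1) and (I2). To do so, start at a large radius and interpolate $c$ and the logarithms of the other constants slowly in $\log r$.

\subsection{Step 1: The Base Model}
We build pairs $(E_i,u)$, $0\le i\le d$, which satisfy (I1). The end of $E_i$ will be conical, with $i$ two-spheres and nilmanifold $X_i$.

Let $E_0=\R^m\times S^b$ with $u=-\frac\epsilon2\log(1+r^2)$. Then
\[
Q(u)\ge\frac{\epsilon(m-2)-\Lambda\epsilon^2}{1+r^2}>0 .
\]
Far out we change $u$ to $-\epsilon\log r$ with a cutoff.

Suppose $E_{i-1}$ has been built. Its end carries the circle bundle $L$ pulled back from $X_i\to X_{i-1}$. We first construct a space $\hat E$ over which $L$ extends.

If $i\le d'$, put $\hat E=E_{i-1}\times S^2$. Inductively this is $\R^m\times X_{i-1}$ times spheres, so $L$ extends by pullback.

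If $i>d'$, fix a cross section $C=\{r=r_1\}$ of the end. Choose a transverse section $s$ over $C$ of the line bundle associated to $L$, with nonempty zero set $\Sigma$. Then $\Sigma$ has codimension three in $E_{i-1}$. Along $C\setminus\Sigma$, use $s/|s|$ to glue $L$ on the outer side of $C$ to the trivial bundle on the inner side. This gives a circle bundle on $E_{i-1}\setminus\Sigma$ which has degree $\pm1$ on a small two-sphere linking $\Sigma$. Pull it back to $\hat E=E_{i-1}^\Sigma$, and give $\hat E$ the metric and function of Lemma \ref{l:drill}.

In both cases let $E_i$ be the total space of the bundle. Choose a connection $\theta$ which is a constant multiple of $\theta_i$ outside a compact set. Let $\ell$ be a function which equals $1$ on a large compact set, and whose slope then passes slowly from $0$ to $-a_i$. Give $E_i$ the metric $g_{\hat E}+\delta^2\ell^2\theta^2$.

The untwisted warped product of $\hat E$ with a circle of radius $\ell$ satisfies (I1). Where $\ell=1$ this follows from (I1) on $\hat E$, including $Q(u)>0$, and elsewhere it follows from Lemma \ref{l:slopes}. By \eqref{e:conn}, (I1) therefore holds on any given compact part of $E_i$ when $\delta$ is small. Outside a compact set independent of $\delta\le1$, it holds by Lemma \ref{l:slopes}.

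We have $\pi_1(E_{d'})=\pi_1(X_{d'})=F/(F\cap N')$. For $i>d'$ the bundle has degree $\pm1$ on a two-sphere in $\hat E$, so its fiber is null homotopic. Thus $\pi_1(E_i)\cong\pi_1(\hat E)\cong\pi_1(E_{i-1})$, compatibly with the projections of the ends. This gives (I4) for $E_d$. Adding a large constant to $u$ gives (I2), and adjusting constants gives (I3). This proves Proposition \ref{p:1}. \qed

\subsection{Step 2: Untwisting}
A twisted end is locally isometric to an untwisted one, so Lemma \ref{l:slopes} applies to it. Adjust constants so that $\lambda=1/\sqrt n$. Slowly raise $\gamma$ from $0$ to $\frac12$, and then slowly lower $\beta$ from $1$ to $-A$. Keep these slopes until the radius $h$ of $S^{m-1}$ satisfies $h\le r^{-3a_d-3}$.

In a unitary trivialization over $F\backslash N$, the flat connection is $d+\omega$ for a fixed smooth form $\omega$. On an interval $[r_1,2r_1]$ replace it by $d+\chi(r/r_1)\omega$, where $\chi$ falls from $1$ to $0$. Each derivative along $F\backslash N$ costs at most $Cr^{a_d}$, and the Christoffel symbols in the orthonormal frame are bounded. Hence $|\mathcal F|\le Cr^{2a_d}$ and $|\nabla\mathcal F|\le Cr^{3a_d}$. By \eqref{e:conn} the Ricci tensor changes by $O(r^{-3})$, while $Q(u)$ does not change. For large $r_1$ this is absorbed by the margin $r^{-2}$ in Lemma \ref{l:slopes}.

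Now slowly raise $\beta$ to $1$, and then lower $\gamma$ to $0$. All slopes have stayed at most $1$, so condition (2) of Lemma \ref{l:slopes} has been preserved. We have reached an untwisted conical end, and it remains to adjust constants. This proves Proposition \ref{p:2}. \qed

\subsection{Step 3: Extending the Lattice}
We first choose the representation.

\begin{lemma}\label{l:rep}
If $F'/F\cong\Z/p$ with $p$ prime, there is a nontrivial representation $\varrho:F'/F\to U(m/2)$ whose flat bundle over $F'\backslash N$ is topologically trivial.
\end{lemma}

\begin{proof}
Let $L$ be the flat line bundle of a faithful character of $F'/F$, and put $x=[L]-1\in K(F'\backslash N)$. Then $x^{d+1}=0$ and $(1+x)^p=1$.

If $p\le d$, we use that $px$ is a multiple of $x^2$. This gives $p^dx=0$, so the sum of $p^d\le d^d$ copies of $L$ is stably trivial.

If $p>d$, then $(1+x)^p-1$ equals $px$ times a unit, so $px=0$. Consider the equations
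\[
\sum_{i=1}^{d^2+1}\binom{b_i}{s}=0,\qquad 1\le s\le d,
\]
over $\Z/p$. They have no constant terms, and the sum of their degrees is less than the number of variables. By the Chevalley--Warning theorem they have a nonzero solution. For this solution $\bigoplus L^{b_i}$ is stably trivial.

In either case add trivial lines to reach rank $m/2$, using \eqref{e:m}. A stably trivial complex bundle of rank at least $d/2$ over a $d$-complex is trivial.
\end{proof}

If $F'=F$, let $\varrho$ be trivial. Choose $q$ disjoint free orbits of $F'/F$ in $\R^m$, and let $\mathcal P$ be their union. Set
\[
v_0(x)=\sum_{y\in\mathcal P}|x-y|^{-1},\qquad D=v_0^{-1}\sum_{y\in\mathcal P}|x-y|^{-3}.
\]
Then $-\Delta v_0=(m-3)Dv_0$ and $|\nabla v_0|^2\le Dv_0^2$. In the operator norm $|\nabla^2v_0|\le2Dv_0$. Moreover $|\mathcal P|^{-2}v_0^2\le D\le v_0^2$.

As $x\to y\in\mathcal P$, the function $v_0$ is asymptotic to $|x-y|^{-1}$ in the scale invariant $C^2$ sense. At infinity it is asymptotic to $|\mathcal P|/|x|$. Using radial cutoffs, we obtain an invariant function $v$ which equals these models near $\mathcal P$ and near infinity. It satisfies
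\[
-\Delta v\ge(m-4)Dv,\qquad|\nabla v|^2\le2Dv^2,\qquad|\nabla^2v|\le3Dv,\qquad cv^2\le D\le Cv^2 .
\]
Replace $v(x)$ by $R^{-1}v(x/R)$, and rescale $\mathcal P$ and $D$ accordingly. The inequalities are unchanged. Now $v=|x-y|^{-1}$ on the balls $B_{cR}(y)$, and $v\le C/R$ outside them.

On $(\R^m\setminus\mathcal P)\times S^b\times(S^2)^d\times N$ take
\[
g=|dx|^2+g_{S^b}+\sum g_{S^2}+\sum v^{2a_i}\theta_i^2,\qquad u=\epsilon\log v .
\]
The group $F'$ acts freely and isometrically, by $\varrho$ on $\R^m$ and by left translation on $N$. Put $w=\log v$, so that $|\nabla w|^2\le2D$ and $|\nabla^2w|\le5D$ on $\R^m$. The Laplacian of the total space satisfies $-\Delta w\ge(m-4-2a)D\ge\frac34mD$. Hence
\[
Q(u)\ge\big(\tfrac34\epsilon m-2\Lambda\epsilon^2\big)D=\tfrac14\epsilon mD\ge(5a+2)D .
\]
By \eqref{e:warp}, the Ricci curvature is at least $-5aD$ along $\R^m$, positive along the spheres, and at least $-Cv^4$ along $N$. Also $-\Delta u\le Cv^2$, while $e^{4u}=v^{4\epsilon}$. So for large $R$, (I1) and (I2) hold outside the balls $B_{cR}(y)$.

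In the quotient by $F'$, each orbit of punctured balls is exactly a piece of a standard $F$-end. For large $R$ we replace the $i$th one by $E^i\setminus\{r>cR\}$. At infinity we have a conical $F'$-end twisted by $\varrho$, to which we apply Proposition \ref{p:2}. The complement of the balls has fundamental group $F'$, so van Kampen's theorem gives $\pi_1(E')=F'/K'$. This proves Proposition \ref{p:3}, and completes the proof of Theorem \ref{t:A}. \qed

\section{Equivariant Mapping Classes and Volume}\label{s:mcg}

We prove Lemma \ref{l:loop} and Proposition \ref{p:twist}.

\subsection{A Loop on the Base}
Attach a small trivial handle to a line in $\mathbb{CP}^2$. This gives an embedded torus $T=S^1\times S^1$ which generates $H_2(\mathbb{CP}^2)$. Consider the loop of circles $\Sigma_t=\{t\}\times S^1$, $t\in\R/\Z$.

Apply Lemma \ref{l:drill} to this family, with the Fubini--Study metric, $u=0$ and $\Lambda=12$. Then apply Lemma \ref{l:conf} with a small $\delta$. We get a bundle over the circle with fibers
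\[
B_t=(\mathbb{CP}^2)^{\Sigma_t}\times S^4
\]
and a smooth family of metrics with $\Ric>0$ on the fibers. Trivialize the bundle over $[0,1]$. This gives metrics $h_t$ on the simply connected manifold $B^{10}=B_0$, and a diffeomorphism $\psi$ with $h_1=\psi^*h_0$.

Let $X=\mathbb{CP}^2\setminus\Sigma_0$. By duality $H^2(X)\cong H_2(\mathbb{CP}^2,\Sigma_0)\cong\Z^2$. A basis consists of $e_1=[T]$ and the class $e_2$ of a chain $C$ with $\partial C=\Sigma_0$. Extend the motion of the circles to an ambient isotopy. Its time one map fixes $e_1$. By the prism formula it changes $[C]$ by the track of $\partial C$, which is $\pm[T]$.

Pull these classes back by the projection $B\to X$, which is defined continuously for all $t$. After changing the sign of $e_2$ if necessary,
\begin{equation}\label{e:shear}
\psi^*e_1=e_1,\qquad\psi^*e_2=e_2-e_1 .
\end{equation}

Let $P\to B$ be the principal $T^2$-bundle with classes $(e_1,e_2)$. The space $X$ is simply connected, and $B\to X$ has a section up to homotopy. Hence $(e_1,e_2):\pi_2(B)\to\Z^2$ is onto, and $P$ is simply connected.

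The $SU(2)$-bundle associated to $P$ by $(\alpha,\beta)\mapsto e^{i\beta}$ is pulled back from $X$. Since $X$ has the homotopy type of a $3$-complex, this bundle is trivial. A trivialization gives the map $U$.

\subsection{Proof of Lemma \ref{l:loop}}
Let $h$ be a metric on $B$ with $\Ric>0$, and let $H$ be an inner product on the Lie algebra of $T^2$. Let $\theta$ be a connection whose curvature $\mathcal F$ is $h$-harmonic. For a function $\Phi$ on $B$ with values in symmetric forms, consider
\[
g=h+(\delta^2H+\delta^4\Phi)(\theta,\theta).
\]
Let $\xi$ be a fixed element of the Lie algebra and let $\zeta$ be a unit horizontal vector. Since $\mathcal F$ is coclosed, the Ricci formulas for torus bundles \cite[Section 4]{Lott} give
\begin{align*}
\Ric(\xi,\xi)&=\delta^4\big(\tfrac14|H(\xi,\mathcal F)|^2-\tfrac12\Delta\Phi(\xi,\xi)\big)+O(\delta^6),\\
\Ric(\xi,\zeta)&=O(\delta^4),\qquad\Ric(\zeta,\zeta)=\Ric_h(\zeta,\zeta)+O(\delta^2).
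\end{align*}
As in \cite{GPT}, take the unique $\Phi$ of mean zero which makes the first bracket constant on $B$ for each $\xi$. The constant is the mean of $\frac14|H(\xi,\mathcal F)|^2$. It is positive for $\xi\neq0$, because $e_1$ and $e_2$ are independent. So $\Ric_g>0$ for small $\delta$, uniformly in compact families of data.

Choose connections $\theta_t$ with $h_t$-harmonic curvature, depending smoothly on $t$. Let $S(\alpha,\beta)=(\alpha,\beta-\alpha)$, and choose a path $H_t$ with $H_1=S^*H_0$. These data define the metrics $g_t$.

By \eqref{e:shear}, $\psi$ lifts to an $S$-equivariant diffeomorphism $\phi$ of $P$. The connections $S^{-1}\phi^*\theta_0$ and $\theta_1$ both have $h_1$-harmonic curvature, so their curvatures agree. As $B$ is simply connected, we can make them equal by composing $\phi$ with a gauge transformation. Then $g_1=\phi^*g_0$. \qed

\subsection{Proof of Proposition \ref{p:twist}}
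The diffeomorphism $\Psi(w,x,z)=(w,U(w)^{-1}x,z)$ of $Y$ conjugates \eqref{e:action} to the action on $P$ alone. The metrics
\[
G_t=g_0+\delta^2\big(|dx-t\,(dU)U^{-1}x|^2+|dz|^2\big)
\]
are invariant under \eqref{e:action}. By \eqref{e:conn} they have $\Ric>0$ for a small $\delta$, which we now fix. They join $g_Y=g_0+\delta^2g_{S^{m+4}}$ to $\Psi^*g_Y$.

Follow this path by the $q$ paths
\[
\Psi^*\big((\phi^i)^*g_t+\delta^2g_{S^{m+4}}\big),\qquad i=0,\dots,q-1 ,
\]
reparametrized to be smooth at the junctions. All these metrics are $T^2$-invariant. The last one is $\phi_q^*g_Y$ with $\phi_q=(\phi^q\times\mathrm{id})\circ\Psi$. Since $S^q(1,q)=(1,0)$, the map $\phi_q$ conjugates the two circle actions.

Every metric used is isometric to some $G_t$ or some $g_t+\delta^2g_{S^{m+4}}$. These form a compact family which does not depend on $q$, so one value of $V_*$ works for all $q$. \qed

\section{Noncollapsed Necks and Gluing Blocks}\label{s:noncollapsed}

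\subsection{Proof of Proposition \ref{p:neck}}
We follow \cite{CN}. Normalize the $h_t$ to have volume $V$. By Moser's argument, applied in the quotient by the finite group, we may assume that they have the same volume form. Rescale $\Omega$ so that its boundary is $(Y,h_0)$. Choose $\kappa_0>\kappa_1>1$ such that the principal curvatures of $\partial\Omega$ exceed $\kappa_0$ and $\Ric_{h_t}>(n-2)\kappa_0^2$ for all $t$.

On $[1,e^L]\times Y$ take $dr^2+f(r)^2h_{t(r)}$, where
\[
f(1)=1,\qquad f'=\kappa_0-(\kappa_0-\kappa_1)\frac{\log r}L,\qquad t(r)=\chi\Big(\frac{\log r}L\Big).
\]
Here $\chi$ rises from $0$ to $1$ and is constant near the ends. Then $r\le f\le\kappa_0r$, $|t'|\le C/(Lr)$ and $|t''|\le C/(Lr^2)$. Since $\partial_th_t$ is trace free, for a unit tangential vector $\xi$ we get
\begin{align*}
\Ric(\partial_r,\partial_r)&=-(n-1)\frac{f''}f-\frac14|t'|^2|\partial_th_t|^2\ge\Big(\frac cL-\frac C{L^2}\Big)r^{-2},\\
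|\Ric(\partial_r,\xi)|&\le\frac CLr^{-2},\qquad\qquad\Ric(\xi,\xi)\ge\Big(c-\frac CL\Big)r^{-2}.
\end{align*}
So $\Ric>0$ for large $L$. The inner boundary has principal curvatures $-\kappa_0$, and Lemma \ref{l:glue} applies. The outer boundary has principal curvatures $\kappa_1/f$, so it has type $h_1$. For large $L$, the result has diameter at most $3e^L$ and volume at least $Ve^{nL}/(2n)$. \qed

\subsection{Smoothing an Edge}
Let $j\in\{3,4\}$. On the unit sphere $S^{j+m+1}\subset\R^{j+1}\times\R^{m+1}$ write $y=|z|$. The round metric is $g_H+y^2g_{S^m}$, where $H$ is a hemisphere of dimension $j+1$. On $H$ we have $\nabla^2y=-yg_H$ and $|\nabla y|^2=1-y^2$.

Let $W$ be a compact $O(m+1)$-invariant domain in this sphere, and let $\rho>0$ be a smooth invariant function on $W$. For $\sigma,\tau,\mu>0$ put
\[
s=\frac y{\sigma\rho},\qquad\la s\ra=(1+s^2)^{1/2},\qquad\zeta=\la s\ra^{-1/2},
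\]
and define a smooth metric on $P\times W$ by
\begin{equation}\label{e:G}
\begin{gathered}
G=e^{2u}\big(g_H+h^2g_{S^m}+f^2g_0\big),\\
u=\tau\zeta,\qquad h=\tfrac12y(1+\zeta),\qquad f=\mu\sigma\rho\la s\ra .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:edge}
There are $\tau_0,\mu_0>0$ with the following property. Given $W$, $\rho$, $\tau_1\in(0,\tau_0]$ and $\kappa<j+m+d$, we have $\Ric_G>\kappa G$ for all sufficiently small $\sigma$, all $\tau\in[\tau_1,\tau_0]$ and all $\mu\le\mu_0$. The same holds with the factor $P$ omitted and $d=0$.
\end{lemma}

\begin{proof}
Decreasing $\mu$ only increases the Ricci curvature along $P$, so we may take $\mu=\mu_0$.

\emph{The flat model.} On $\R^j\times\R^{m+1}\times P$ consider
\[
G_\infty=e^{2\tau\zeta}\big(|dx|^2+ds^2+h_0^2g_{S^m}+f_0^2g_0\big),\qquad h_0=\tfrac12s(1+\zeta),\quad f_0=\mu_0\la s\ra .
\]
We have $\zeta'=-\frac12s\la s\ra^{-5/2}$ and $\zeta''\le\frac34\la s\ra^{-5/2}$. Direct computation gives $h_0\le s$ and $\frac12\le h_0'\le\frac12(1+\zeta)$, together with
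\begin{gather*}
-\frac{h_0''}{h_0}\ge\frac18\la s\ra^{-5/2},\qquad\frac{1-h_0'^2}{h_0^2}\ge\frac{1-\zeta}{2s^2}\ge\frac18\la s\ra^{-2},\\
\frac{f_0''}{f_0}=\la s\ra^{-4},\qquad\frac{h_0'f_0'}{h_0f_0}\le\la s\ra^{-2}.
\end{gather*}
Since $m-1>8d$, for small $\mu_0$ the metric in parentheses has $\Ric\ge c\la s\ra^{-5/2}$ along $\R^{m+1}\times P$. Along $\R^j$ its Ricci curvature vanishes. In this metric
\[
-\Delta\zeta\ge\tfrac14(m-3)\la s\ra^{-5/2},\qquad|\nabla^2\zeta|+|\nabla\zeta|^2\le C\la s\ra^{-5/2}.
\]
By \eqref{e:conf} there is $\tau_0>0$ such that
\begin{equation}\label{e:model}
\Ric_{G_\infty}\ge c\tau\la s\ra^{-5/2}G_\infty\qquad\text{for }\tau\le\tau_0 .
\end{equation}
We also require $\Ric_{g_0}\ge(m+d-1)\mu_0^2$.

\emph{The region $s\le1$.} Rescale by $1/(\sigma\rho)$ at a point of this region. As $\sigma\to0$ the metrics converge smoothly, and uniformly in the point, to $G_\infty$. So $\Ric_G\ge c\sigma^{-2}G$.

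\emph{The region $s\ge1$, $y\le y_0$.} Write $h=ye^{v_1}$ and $f=ye^{v_2}$. Then $u,v_1,v_2$ are functions of $\log s$ whose first two derivatives are $O(s^{-1/2})$. With $e=dy/|dy|$ we have
\begin{gather*}
d\log s=y^{-1}(e+O(y)),\qquad d\log y=y^{-1}(e+O(y)),\\
\nabla^2\log s=-y^{-2}(e\otimes e+O(y)).
\end{gather*}
The constants depend on $\rho$ but not on $\sigma$.

Expand $\Ric_G$ by \eqref{e:warp} and \eqref{e:conf}. Compare it with the expansion for $(\sigma\rho)^2G_\infty$ at the same value of $s$, with $\rho$ frozen at the point and $e$ as the radial direction. There are three kinds of terms.
\begin{enumerate}
\item The intrinsic curvatures of the fibers agree.
\item The curvature of $H$ and the terms involving only $\log y$ exceed their flat counterparts by exactly $(j+m+d)e^{-2u}G$.
\item Each remaining term contains a derivative of $u$, $v_1$ or $v_2$. It differs from its flat counterpart by $O(s^{-1/2}/y)$.
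\end{enumerate}
Since $u=O(s^{-1/2})$ and $y=\sigma\rho s$, \eqref{e:model} gives
\[
\Ric_G\ge\big(j+m+d+c\tau s^{-1/2}y^{-2}-Cs^{-1/2}y^{-1}\big)G .
\]
This is at least $(j+m+d)G$ if $y_0$ is small, and the choice of $y_0$ does not depend on $\sigma$.

\emph{The region $y\ge y_0$.} Here $G$ converges smoothly as $\sigma\to0$ to
\begin{equation}\label{e:sing}
g_H+\tfrac14y^2g_{S^m}+\mu_0^2y^2g_0 .
\end{equation}
This metric has $\Ric\ge j+m+d$, because $4(m-1)\ge m+d-1$ and $\Ric_{g_0}\ge(m+d-1)\mu_0^2$.

The proof with $P$ omitted is the same.
\end{proof}

Let $\hat g(\sigma,\tau,\mu)$ be the metric \eqref{e:G} on $Y$ given by $j=3$, $W=S^{m+4}$ and $\rho=1$. It is $T^2$-invariant, and its volume is proportional to $\mu^d$. For $\mu=\mu_0$ its volume is at least the volume $v_0$ of \eqref{e:sing}, since $u\ge0$, $h\ge y/2$ and $f\ge\mu y$.

Fix $\sigma_*$ so that, for $\sigma\le\sigma_*$, the metric $\hat g(\sigma,\tau_0,\mu_0)$ has $\Ric>(n-2)/4$, and its base metric on $S^{m+4}$ has $\Ric>0$.

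\begin{lemma}\label{l:path}
The metric $\hat g(\sigma_*,\tau_0,\mu_0)$ is joined to $g_Y$ by $T^2$-invariant metrics with $\Ric>0$.
\end{lemma}

\begin{proof}
Write the metric as $g_b+\varphi^2g_0$. First multiply $\varphi$ by a small constant $c$. Then replace $c\varphi$ by $c((1-t)\varphi+t)$. The horizontal Ricci tensor is pointwise a convex combination of its initial value and $\Ric_{g_b}$, so it is positive. The vertical one is positive for small $c$. We arrive at a product, and it remains to deform $g_b=e^{2u}g_b'$ to a round metric.

With $y=\sin\vartheta$ we have
\[
g_b'=d\vartheta^2+\cos^2\vartheta\,g_{S^3}+h(\sin\vartheta)^2g_{S^m},
\]
where $h$ is increasing and concave in $y$, with $h'(0)=1$. Every metric of this form has positive sectional curvature. So interpolating $h(y)$ linearly with $y$ joins $g_b'$ to the round metric.

Finally, by \eqref{e:conf} the tensor $v\,\Ric_{v^{-2}g_b'}$ is concave as a function of $v>0$. Interpolating $v$ linearly from $e^{-u}$ to $1$ therefore joins $g_b$ to $g_b'$ with $\Ric>0$. Rescaling the two factors of the product finishes the proof.
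\end{proof}

Decrease $V_*$ so that this path is $V_*$-admissible and $V_*\le2^{1-n}v_0$.

\subsection{Proof of Proposition \ref{p:block}}
Take $j=4$, so that the base is $S^{m+5}\subset\R\times\R^4\times\R^{m+1}$, and let $o=(1,0,0)$. Choose $R<\pi/3$ and $\tau\le\tau_0$ so small that
\[
(e^{-\tau}\cos R)^{n-1}>1-\eta .
\]
Let $x_1,\dots,x_p\in B_R(o)\cap\{z=0\}$ be a free orbit of the rotation $e^{2\pi i/p}$. For small $r>0$ put
\[
W=\overline{B_R(o)}\setminus\bigcup_iB_r(x_i).
\]
Choose $\rho$ invariant under $O(m+1)\times\Z/p$, and equal near each boundary sphere to the sine of the distance to its center.

By Lemma \ref{l:edge} we can choose $\sigma\le\sigma_*$ so that, for all $\mu\le\mu_0$ and $\tau'\in[\tau,\tau_0]$:
\begin{itemize}
\item the metric \eqref{e:G} on $\mathcal A=P\times W$ has $\Ric>0$;
\item $\hat g(\sigma,\tau',\mu)$ has $\Ric>(n-2)\cos^2r$.
\end{itemize}
Since $V\le2^{1-n}v_0$ and $\cos r>\frac12$, there is $\mu\le\mu_0$ for which $\hat g=\hat g(\sigma,\tau,\mu)$ satisfies $\hat g^V=\cos^2r\,\hat g$. Use this $\mu$ on $\mathcal A$. Statement (1) is clear.

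Near a boundary sphere, let $t$ be the distance to its center. The function $s$ is independent of $t$, and
\[
G=e^{2u}dt^2+\sin^2t\,\hat g .
\]
So the level sets are umbilic, with principal curvatures $e^{-u}\cot t$ in the direction of increasing $t$. Here $0\le u\le\tau$. Rescaling $\mathcal A$ by $\cot r$ gives (4). The outer boundary has type $c^2\hat g$ for every $c<e^{-\tau}\cos R$. Taking $c$ close to this bound gives (3), with $V'=(c/\cos r)^{n-1}V$.

For (2), first increase $\mu$ to $\mu_0$. The volume increases, so the metrics normalized to volume $V$ are $c_\mu^2\hat g(\sigma,\tau,\mu)$ with $c_\mu\le\cos r$. They have $\Ric>n-2$. Next increase $\tau$ to $\tau_0$, and then $\sigma$ to $\sigma_*$. Along these two paths $\Ric>(n-2)/4$ and the volume is at least $v_0\ge2^{n-1}V$, so they are $V$-admissible. Finish with the path of Lemma \ref{l:path}. This proves Proposition \ref{p:block}, and completes the proof of Theorem \ref{t:B}. \qed

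\begin{thebibliography}{99}
\bibitem{Besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{BWW} B. Botvinnik, M. Walsh, D. Wraith, Homotopy groups of the observer moduli space of Ricci positive metrics, Geom. Topol. 23 (2019).
\bibitem{BNS7} E. Bru\`e, A. Naber, D. Semola, Fundamental groups and the Milnor conjecture, Ann. of Math. 201 (2025), 225--289; arXiv:2303.15347.
\bibitem{BNS6} E. Bru\`e, A. Naber, D. Semola, Six-dimensional counterexample to the Milnor conjecture, J. Eur. Math. Soc.; arXiv:2311.12155.
\bibitem{BNSnil} E. Bru\`e, A. Naber, D. Semola, Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature, arXiv:2504.09603.
\bibitem{CMT} G. Carron, I. Mondello, D. Tewodrose, Kato meets Bakry--\'Emery, preprint, 2023.
\bibitem{CN} T. Colding, A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, Geom. Funct. Anal. 23 (2013).
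\bibitem{GPT} P. Gilkey, J. Park, W. Tuschmann, Invariant metrics of positive Ricci curvature on principal bundles, Math. Z. 227 (1998).
\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding maps, Publ. Math. IH\'ES 53 (1981).
\bibitem{HS} B.-X. Han, K.-T. Sturm, Curvature-dimension conditions under time change, Ann. Mat. Pura Appl. 201 (2022).
\bibitem{Huang} H. Huang, Fundamental groups in the five dimensional Pan--Rong conjecture, arXiv:2609.09080.
\bibitem{HH} H. Huang, X.-T. Huang, Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open $4$-manifolds, arXiv:2502.03259.
\bibitem{HNW} E. Hupp, A. Naber, K.-H. Wang, Lower Ricci curvature and nonexistence of manifold structure, Geom. Topol. 29 (2025), 443--477.
\bibitem{KW} V. Kapovitch, B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.
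\bibitem{Lott} J. Lott, Dimensional reduction and the long-time behavior of Ricci flow, Comment. Math. Helv. 85 (2010).
\bibitem{Milnor} J. Milnor, A note on curvature and fundamental group, J. Differential Geom. 2 (1968).
\bibitem{Pan} J. Pan, Nonnegative Ricci curvature, stability at infinity and finite generation of fundamental groups, Geom. Topol. 23 (2019).
\bibitem{PR} J. Pan, X. Rong, Ricci curvature and isometric actions with scaling nonvanishing property, preprint, 2018.
\bibitem{Perelman} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in \emph{Comparison Geometry}, MSRI Publ. 30, 1997.
\bibitem{RT} P. Reiser, F. Tripaldi, Surgery and positive Bakry--\'Emery Ricci curvature, arXiv:2410.18859.
\bibitem{SY} J.-P. Sha, D. Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, J. Differential Geom. 33 (1991).
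\bibitem{Wei} G. Wei, Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups, Bull. Amer. Math. Soc. 19 (1988).
\bibitem{Wilking} B. Wilking, On fundamental groups of manifolds of nonnegative curvature, Differential Geom. Appl. 13 (2000).
\bibitem{WY} N. Wu, Z. Yan, Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups, arXiv:2608.15505.
\end{thebibliography}

\end{document}
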